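\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\al}{\alpha}
\newcommand{\id}{\mathrm{id}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[The topological expansion at arbitrary coupling]{The topological expansion of spherical integrals and Dyson transition probabilities at arbitrary coupling}
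\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the logarithm of the Harish-Chandra-Itzykson-Zuber integral, and of its analogue for each $\beta>0$, has an asymptotic expansion to all orders in $1/N$ at every real coupling. We assume that one of the two limiting spectra has a density locally bounded below on an interval, together with a condition at the edges. The coefficients are analytic in the coupling and in the two empirical measures. This gives the transition probabilities of the Dyson Brownian motion with any polynomial relative precision. For targets with density bounded below, it also shows that the value function of the controlled Dyson equation is a classical solution of its Hamilton-Jacobi-Bellman equation.
\end{abstract}

\section{Introduction}

The large deviations of the Dyson Brownian motion lead to a control problem on the space of probability measures. Bertucci, Lions and Souganidis \cite{BLS} recently characterized its value function as the unique viscosity solution of a Hamilton-Jacobi-Bellman (HJB) equation, one of their aims being the asymptotics of the transition probabilities. The value function describes these probabilities up to a factor $e^{o(N^2)}$. Here we determine them up to a factor $1+O(N^{-K})$, for every $K$.

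We first describe the problem and the results. The precise statements are Theorem \ref{main} and its corollaries.

Fix $\beta>0$ and set $\al=\beta/2$. The Dyson Brownian motion is the system
\[
d\lambda^i_t=\frac1N\sum_{j\ne i}\frac{dt}{\lambda^i_t-\lambda^j_t}+\frac{dW^i_t}{\sqrt{\al N}},\qquad i=1,\dots,N,
\]
with reflection at collisions when $\beta<1$. Its transition density from $x$ to $b$ in time $\tau$ is (see \cite{BF,R})
\begin{equation}\label{heat}
p_N(\tau;x,b)=\frac1{Z_N}\Big(\frac{\al N}{\tau}\Big)^{\frac{N+\al N(N-1)}2}\prod_{i<j}|b_i-b_j|^\beta\;e^{-\frac{\al N}{2\tau}(|x|^2+|b|^2)}J_N(x,Nb/\tau),
\end{equation}
where $Z_N=\int_{b_1<\dots<b_N}\prod_{i<j}|b_i-b_j|^\beta e^{-|b|^2/2}db$ and $J_N$ is the multivariate Bessel function. For $\beta=1$ and $\beta=2$ it is the spherical, or Harish-Chandra-Itzykson-Zuber (HCIZ), integral
\[
J_N(x,b)=\int\exp\big(\al\operatorname{Tr}[\operatorname{diag}(x)\,U\operatorname{diag}(b)\,U^*]\big)\,dU
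\]
over the orthogonal and the unitary group. The only quantity in \eqref{heat} that is not explicit is
\[
\I_N(\theta;x,b)=\al^{-1}\log J_N(x,N\theta b),
\]
and $\theta$ is called the coupling.

It has been expected since the work of Itzykson and Zuber \cite{IZ} that $\I_N$ has a topological expansion
\begin{equation}\label{exp}
\I_N(\theta;x,b)\sim\sum_{k\ge0}N^{2-k}F_k(\theta;\mu_x,\mu_b),
\end{equation}
where $\mu_x$ and $\mu_b$ are the empirical measures. The leading term was found by Matytsin \cite{M} and established by Guionnet and Zeitouni \cite{GZ}; see also Guionnet \cite{G}, Huang and McSwiggen \cite{HM} for general $\beta$, and Maillard and Mourrat \cite{MM} for its computation.

The Taylor coefficients of \eqref{exp} at $\theta=0$ were identified by Collins \cite{C}, Goulden, Guay-Paquet and Novak \cite{GGN} and, for general $\beta$, Chapuy and Do\l\k{e}ga \cite{CD}. For small $\theta$, the expansion was proved by Guionnet and Novak \cite{GN} when $\beta=2$, and up to the constant term by Figalli and Guionnet \cite{FG} when $\beta=1$; see also Novak \cite{N}. To our knowledge, apart from matrices of small rank \cite{GM} and exactly solvable spectra, no term beyond the first was known for large $\theta$. In \eqref{heat} this means that the existing expansions require a long time $\tau$.

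We prove \eqref{exp} for all $\theta>0$ and all $\beta>0$. The simplest case of the result is the following. Suppose that $\mu_b$ converges, without outliers, to a measure with density bounded below on the interval which supports it. Then \eqref{exp} holds for \emph{arbitrary} bounded $x$. Square root edges are also covered. No smoothness of the limits and no rigidity of the points is required. The $F_k$ are analytic, so there is no phase transition.

Some hypothesis on the spectra is needed. If both limits are $\frac12(\delta_{-1}+\delta_1)$, the integral reduces to a Jacobi ensemble in a linear potential, which has a transition at finite $\theta$. We do not treat the case in which both limits have gaps.

The proof has three parts. We first solve the limit problem in terms of two conformal maps, and show that the solution is never degenerate. We then expand one step of the branching rule which reduces $J_N$ to $J_{N-1}$. The resulting linear equations continue all the perturbative series $F_k$ analytically along the real axis. Finally, we compare $J_N$ with the truncated series by a verification argument. The branching rule plays the role of the dynamic programming principle, and the control is the order in which the $b_j$ are removed.

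The relation between the two conformal maps is Matytsin's \cite{M}; related descriptions appear in Zinn-Justin \cite{Z} and, for tilings, in Kenyon and Okounkov \cite{KO}. The identity behind the one step expansion is of the type introduced by Gorin and Huang \cite{GH}, and we iterate it as in Borot and Guionnet \cite{BG}. Verification with a smooth solution of the limit equation is the method of Cardaliaguet, Delarue, Lasry and Lions \cite{CDLL} for mean field games.

\subsection*{Organization of the paper}
Section \ref{sec:pre} collects the facts we need about Bessel functions. Section \ref{sec:lim} is devoted to the limit problem. In Section \ref{sec:step} we expand one step of the branching rule, and in Section \ref{sec:coef} we construct the $F_k$. Section \ref{sec:main} contains the proof of the expansion and its consequences.

\subsection*{Notation and terminology}
We write $\mu_x=\frac1n\sum\delta_{x_i}$ and $\osc x=\max x_i-\min x_i$ for $x\in\R^n$, as well as $G_\mu(z)=\int(z-y)^{-1}d\mu(y)$ and $M_2(\mu)=\int y^2d\mu$. The sign $\oint$ includes the factor $1/2\pi i$. If $f$ is holomorphic near a Jordan curve $\Gamma$, then $[f]_-(z)=\oint_\Gamma f(t)(z-t)^{-1}dt$ for $z$ outside $\Gamma$, so that $f-[f]_-$ extends holomorphically inside. We call $f$ \emph{admissible} on $\Gamma$ if it has no zero on $\Gamma$ and has winding number $-1$.

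\section{Preliminary facts}\label{sec:pre}

\subsection{The Bessel functions and their branching rule}
The facts in this subsection are classical; see \cite{OO,GK,F}.

Let $x\in\R^n$ have distinct coordinates, let $\omega$ be a Dirichlet vector with all parameters equal to $\al$, and let $x'\in\R^{n-1}$ be the ordered zeros of $\sum_i\omega_i/(z-x_i)$. They interlace with $x$, and on the box of interlacing points their density is proportional to
\begin{equation}\label{DA}
\prod_{j<k}|x'_j-x'_k|\prod_{i,j}|x_i-x'_j|^{\al-1}.
\end{equation}
We write $\E$ for the expectation, and set $\Delta=\sum\delta_{x_i}-\sum\delta_{x'_j}$. Note that $\la\id,\Delta\ra=\sum\omega_ix_i$. The Bessel functions are given by $J_1(x,b)=e^{\al xb}$ and
\begin{equation}\label{branch}
J_n(x,b)=\E\big[e^{\al b_n\la\id,\Delta\ra}J_{n-1}(x',(b_1,\dots,b_{n-1}))\big].
\end{equation}
They are entire, symmetric in $x$, symmetric in $b$, and invariant under the exchange of $x$ and $b$. Adding $t$ to each $x_i$ multiplies $J_n$ by $e^{\al t\sum b_j}$. Iterating \eqref{branch} writes $J_n$ as a Laplace transform in $b$, hence also in $x$, and gives
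\begin{equation}\label{mono}
\al\min b\le\partial_{x_i}\log J_n(x,b)\le\al\max b .
\end{equation}

The expansion of $J_n$ in Jack polynomials shows that, for small $\theta$,
\begin{equation}\label{taylor}
\I_n(\theta;x,b)=\sum_{d\ge1}\theta^dL_d(\mu_x,\mu_b;n).
\end{equation}
For $n\ge d$, $L_d$ is a polynomial in the moments of the two measures whose coefficients are rational in $n$. It is symmetric in the two measures and homogeneous of degree $d$ in $x$. For $\beta=2$ it is even in $n$ \cite{C,GGN}.

\subsection{Analytic functions of measures}
For a bounded domain $D\subset\C$, let $M(D)$ be the closed span of the $\delta_z$, $z\in D$, in the dual of $H^\infty(D)$. Since $z\mapsto\delta_z$ is holomorphic, the measures carried by any segment in $D$ are dense in $M(D)$. For probability measures on a compact segment in $D$, weak convergence implies convergence in $M(D)$.

If $F$ is holomorphic on an open set of elements of mass one, its differential is a function $\varphi\in H^\infty(D)$, defined up to a constant. We write $D_\mu F=\varphi'$. This is the Wasserstein derivative of \cite{BLS}.

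\subsection{The contraction of the minors}
The next lemma is the only global estimate that we need.

\begin{lemma}\label{contract}
There are $c_0>0$ and an integer $\Lambda\geq2$, depending only on $\al$, with the following property. Let $x\in[a,a+\ell]^n$ have mean at most $a+\ell/2$, and let $n'\le n/\Lambda$. Consider a Markov chain $x=x^{(n)},\dots,x^{(n')}$, each step of which has the law \eqref{DA} tilted by $fe^{r}$, where $f>0$ is nonincreasing in each coordinate and $|r|\le c_0$. Then
\[
\mathbb P\big(\max x^{(n')}>a+3\ell/4\big)\le e^{-c_0n}.
\]
\end{lemma}

\begin{proof}
Removing the factors $e^r$ changes the probability by a factor at most $e^{2c_0n}$. The density \eqref{DA} is log-supermodular. By the FKG inequality, tilting it by $f$ lowers the expectation of every nondecreasing function. For fixed $\omega$, the zeros $x'$ are nondecreasing in $x$. It is therefore enough to consider the chain without tilt, which we continue down to level one.

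The equality $J_n(x,(t,0,\dots,0))=J_n(x,(0,\dots,0,t))$ shows that $x^{(1)}$ has the law of $\sum\omega_ix_i$. Writing $\omega$ in terms of independent Gamma variables, Chernoff's bound gives $\mathbb P(x^{(1)}>a+5\ell/8)\le e^{-c_1n}$. Given $x^{(n')}$ with $\max x^{(n')}>a+3\ell/4$, the same event occurs as soon as the largest point has weight at least $7/8$. This has probability at least $e^{-C_1n'}$. We conclude by taking $\Lambda\ge2C_1/c_1$ and $c_0=c_1/6$.
\end{proof}

\section{The limit problem}\label{sec:lim}

\subsection{A conformal description}
Let $I_1,I_2$ be compact intervals of positive length, let $\mu,\nu$ be probability measures on them, and let $\theta\ge0$. We look for $u\in C^1(I_1)$ and $v\in C^1(I_2)$, with $u',v'>0$ and $\theta uv<1$, such that
\begin{equation}\label{uv}
\int\frac{u'(x)v'(b)\,d\nu(b)}{(1-\theta u(x)v(b))^2}=1\ \text{ on } I_1\qquad\text{and}\qquad\int\frac{u'(x)v'(b)\,d\mu(x)}{(1-\theta u(x)v(b))^2}=1\ \text{ on } I_2 .
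\end{equation}
For $\theta=0$ the solutions are affine. For $\theta>0$, the maps $u$ and $1/(\theta v)$ parametrize two disjoint arcs of the projective line, and the kernel in \eqref{uv} is unchanged if both are composed with the same M\"obius map. We may therefore normalize a solution by
\[
u(I_1)=v(I_2)=[-\rho,\rho],\qquad\theta\rho^2<1 .
\]

\begin{definition}
The triple $(\theta,\mu,\nu)$ is \emph{regular} if \eqref{uv} has, for each coupling in $[0,\theta]$, a normalized solution which depends continuously on the coupling.
\end{definition}

Given a normalized solution, let $x_0=u^{-1}(0)$, $b_0=v^{-1}(0)$ and
\begin{equation}\label{XB}
X(w)=x_0+\int\frac{w\,v'(b)\,d\nu(b)}{1-\theta wv(b)},\qquad B(w)=b_0+\int\frac{w\,u'(x)\,d\mu(x)}{1-\theta wu(x)} .
\end{equation}
The equations \eqref{uv} say exactly that $X$ and $B$ extend $u^{-1}$ and $v^{-1}$.

Both maps are univalent in the disc $|w|<1/(\theta\rho)$, by an argument of Thale \cite{T}. Indeed, in the variable $s=1/w$, the difference quotient of $X$ is an integral of $-(s-t)^{-1}(s'-t)^{-1}$ against a positive measure on $[-\theta\rho,\theta\rho]$. This segment is seen from $s$ and from $s'$ under angles less than $\pi/2$, so the integrand stays in an open half-plane.

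It follows that the formula
\begin{equation}\label{g}
g(X(w))=\theta b_0+\int\Big(\frac{u'(x)}{w-u(x)}-\frac1{X(w)-x}\Big)d\mu(x)
\end{equation}
defines a holomorphic function $g$ on the image of that disc. We define $\tilde g$ by exchanging the roles of the two measures. For $\theta>0$, with $\hat B(w)=B(1/(\theta w))$, we have in the annulus $\rho<|w|<1/(\theta\rho)$
\begin{equation}\label{mat}
\theta\hat B=(G_\mu+g)(X)\qquad\text{and}\qquad\theta X=(G_\nu+\tilde g)(\hat B).
\end{equation}

For $\rho<r<\theta^{-1/2}$, let $D_1(r)$ and $D_2(r)$ be the images of $\{|w|<r\}$ under $X$ and $B$. Below, $r<R$ are two such radii, $\Gamma_i=\partial D_i(r)$, and
\[
p_c=G_\mu+g-\theta c,\qquad\tilde p_z=G_\nu+\tilde g-\theta z .
\]

\begin{lemma}\label{adm}
(i) For $c\in\overline{D_2(R)}$, the function $p_c$ is admissible on $\Gamma_1$, and
\begin{equation}\label{order0}
\tilde g(c)=-\theta\oint_{\Gamma_1}z\,\frac{p_c'(z)}{p_c(z)}\,dz .
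\end{equation}
(ii) For $c\in I_2$ and $t\in[0,1]$, the function $G_\mu+t(g-\theta c)$ is admissible on $\Gamma_1$.

The same holds with the two measures exchanged.
\end{lemma}

\begin{proof}
For $\theta=0$ we have $g=\tilde g=0$ and the claims are clear. For $\theta>0$, \eqref{mat} gives $p_c(X)=\theta(\hat B-c)$. As $w$ describes $|w|=r$, the point $\hat B(w)$ turns clockwise along the image under $B$ of the circle of radius $1/(\theta r)>R$. Hence $p_c$ is admissible. In the variable $b=\hat B$, the right side of \eqref{order0} becomes $\oint(G_\nu+\tilde g)(b)(b-c)^{-1}db=\tilde g(c)$.

For $c\in I_2$, both $G_\mu$ and $p_c$ have negative imaginary part on the upper half of $\Gamma_1$. They are positive at its right real point and negative at its left one. These properties pass to convex combinations and imply admissibility.
\end{proof}

\subsection{The nondegeneracy of the solutions}
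We say that a function of $(\theta,\mu,\nu)$ is \emph{analytic} at a solution if, for every $r_0\in(\rho,\theta^{-1/2})$, it is holomorphic near that point in $\C\times M(D_1(r_0))\times M(D_2(r_0))$, both masses being equal to one.

\begin{proposition}\label{ift}
Every normalized solution persists, in a locally unique and continuous way, under small changes of $\theta$ and of the intervals and under weakly small changes of $\mu$ and $\nu$. The functions $g\in H^\infty(D_1(R))$ and $\tilde g\in H^\infty(D_2(R))$ are analytic at it. In particular, the set of regular triples is open.
\end{proposition}

\begin{proof}
Fix $\rho<r_0<r<R<\theta^{-1/2}$. We take as unknowns a number $\lambda$ and two functions $X,B$ in the disc algebra of radius $R$, with $X(0)=x_0$ and $B(0)=b_0$. We prescribe $X'(0)$ and require that
\[
X(w)=x_0+\lambda\oint_{|t|=r}\frac{w\,G_\nu(B(t))}{1-\theta wt}\,dt,\qquad B(w)=b_0+\oint_{|t|=r}\frac{w\,G_\mu(X(t))}{1-\theta wt}\,dt .
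\]
For $\lambda=1$ and real data this is \eqref{XB}, and the three prescribed values fix the M\"obius freedom. Let
\[
m=\oint\!\!\oint G_\mu(X(w))\,G_\nu(B(t))\,(1-\theta wt)^{-2}\,dw\,dt .
\]
Since $\oint G_\mu(X)dX=\oint G_\nu(B)dB=1$, the first equation gives $\lambda m=1$ and the second gives $m=1$. Thus $\lambda=1$.

The system is holomorphic in all its arguments. Its linearization is Fredholm of index zero, because the two integrals extend holomorphically to $|w|<1/(\theta r)$. It remains to show that an element $(\dot X,\dot B,\dot\lambda)$ of the kernel vanishes. The computation above gives $\dot\lambda=0$. If $\theta=0$, then $\dot X$ is linear with $\dot X'(0)=0$, so $\dot X=0$ and then $\dot B=0$.

Let $\theta>0$. The equations show that $\dot X$ and $\dot B$ are holomorphic in $|w|<1/(\theta\rho)$. Consider, in the annulus of \eqref{mat}, the form
\[
\varpi=\dot{\hat B}\,dX-\dot X\,d\hat B .
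\]
By the second equation, $\theta\hat B-G_\mu(X)$ extends holomorphically across the hole of the annulus. So does its variation $\theta\dot{\hat B}-G_\mu'(X)\dot X$, and hence so does $\varpi$. By symmetry, $\varpi$ also extends to the exterior, including infinity. A holomorphic form on the sphere is zero.

Therefore the vector fields $\dot X/X'$ on $\{|w|<1/(\theta\rho)\}$ and $\dot{\hat B}/\hat B'$ on $\{|w|>\rho\}$, which are holomorphic by univalence, define one vector field on the sphere. It has a double zero at $0$ and a zero at $\infty$, so it vanishes.

The implicit function theorem now applies. Since $g(X)=\theta b_0+[G_\mu(X)]_--G_\mu(X)$ and the radii are arbitrary, $g$ and $\tilde g$ are analytic.
\end{proof}

The higher coefficients will solve linear equations involving the following compact operator on $H^\infty(D_1(R))\times H^\infty(D_2(R))$:
\[
\K(f,\tilde f)=\Big(z\mapsto\theta\oint_{\Gamma_2}\frac{\tilde f(c)\,dc}{\tilde p_z(c)},\ \ c\mapsto\theta\oint_{\Gamma_1}\frac{f(z)\,dz}{p_c(z)}\Big).
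\]

\begin{lemma}\label{fred}
The operator $\operatorname{Id}-\K$ is invertible.
\end{lemma}

\begin{proof}
We may assume that $\theta>0$. Let $(f,\tilde f)$ be a fixed point of $\K$. The formula for $\K$ extends $f(X)$ and $\tilde f(B)$ holomorphically to $|w|<1/(\theta r)$. We can therefore move both contours to the circle $C=\{|w|=\theta^{-1/2}\}$. With $\varpi=f(X)dX+\tilde f(\hat B)d\hat B$, the two equations become
\[
\oint_C\frac{\varpi}{X-z}=0\ \text{ for $z$ inside $X(C)$},\qquad\oint_C\frac{\varpi}{\hat B-c}=0\ \text{ for $c$ inside $\hat B(C)$}.
\]
Also $\oint_C\varpi=0$. Hence a primitive $\Omega$ of $\varpi$ on $C$ extends holomorphically to the exterior of $X(C)$, and also to the exterior of $\hat B(C)$, in both cases including infinity.

By Green's formula, the Dirichlet integrals of these two extensions are multiples of $\oint_C\overline\Omega\,d\Omega$. They are opposite, since $X$ preserves the orientation of $C$ and $\hat B$ reverses it. Both are nonnegative, so $\varpi=0$. Then $f(X)dX$ inside $C$ and $-\tilde f(\hat B)d\hat B$ outside $C$ define a holomorphic form on the sphere, and $f=\tilde f=0$.
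\end{proof}

\subsection{Existence at every coupling}
Choose the left or the right ends of the two intervals. Let $q_\mu(\delta)$ be the length of the shortest closed interval which starts at that end of $I_1$ and has $\mu$-mass at least $\delta$, and define $q_\nu(\delta)$ in the same way. Our hypothesis is the following.

\smallskip\noindent
\textbf{(H)} \emph{On each compact subset of the interior of $I_2$, the measure $\nu$ dominates a positive multiple of the Lebesgue measure. At each of the two ends, either such a domination holds up to the end, or $\nu$ has no atom there and $\liminf_{\delta\to0}\delta^{-1}q_\mu(\delta)q_\nu(\delta)=0$.}

\smallskip
If $\nu$ has a density bounded below on $I_2$, then (H) holds for every $\mu$ and every interval $I_1\supset\supp\mu$. If both measures have square root edges, then $q_\mu q_\nu$ is of order $\delta^{4/3}$ and the edge condition holds. In all cases $\mu$ may have gaps and atoms.

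\begin{proposition}\label{exist}
There is $\varepsilon_0>0$ such that every triple with $\theta|I_1||I_2|\le\varepsilon_0$ is regular. Under {\rm(H)}, the triple $(\theta,\mu,\nu)$ is regular for every $\theta\ge0$.
\end{proposition}

\begin{proof}
The first claim follows from Proposition \ref{ift} at $\theta=0$, weak compactness and scaling. For the second, by the same proposition, it suffices to show that the normalized solutions are compact when $\theta$ stays in a compact subset of $(0,\infty)$.

After a M\"obius map, the two arcs are $\{-e^\xi\}$ and $\{e^\eta\}$, where $\xi=\xi(x)$ and $\eta=\eta(b)$ increase from $0$ to some $T$. Let $x(\cdot)$ and $b(\cdot)$ be the inverse functions, let $P=\xi_\#(\xi'\mu)$ and $Q=\eta_\#(\eta'\nu)$, and let $\sigma(t)=e^t/(1+e^t)^2$. Then \eqref{uv} reads
\[
\theta x'=\sigma*Q\quad\text{and}\quad\theta b'=\sigma*P\quad\text{on }[0,T].
\]
In particular, $\log x'$ and $\log b'$ are $1$-Lipschitz. The measures $\bar\mu=\xi_\#\mu=x'P$ and $\bar\nu=\eta_\#\nu=b'Q$ are the marginals of $\theta^{-1}\sigma(\xi-\eta)P(d\xi)Q(d\eta)$. If $t$ lies between $\xi$ and $\eta$, then $\sigma(\xi-\eta)\le16\sigma(\xi-t)\sigma(\eta-t)$. It follows that, for $t\in[0,T]$,
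\begin{equation}\label{flux}
(\bar\mu+\bar\nu)([t-1,t+1])+\big|\bar\mu([0,t])-\bar\nu([0,t])\big|\le Cx'(t)b'(t).
\end{equation}

Suppose that $T\to\infty$ along a sequence of solutions. Since $\int_0^T(x'+b')=|I_1|+|I_2|$, there are points $t\in[1,T-1]$ at which $x'+b'\to0$. By \eqref{flux}, along a subsequence, $\bar\mu([0,t'])$ and $\bar\nu([0,t'])$ tend to the same limit $s$, uniformly for $|t'-t|\le1$.

Assume that $0<s<1$, or that $s$ corresponds to an end at which the first alternative of (H) holds. Then $\nu\ge c\,db$ on $b([t-1,t+1])$ for a fixed $c>0$. Hence $Q\ge c\,d\eta$ on $[t-1,t+1]$, which contradicts $x'(t)\to0$.

Otherwise, say $s=0$. Fix $\delta>0$, and let $t_1$ be the first point at which one of $\bar\mu([0,t_1])$ and $\bar\nu([0,t_1])$ is at least $\delta$. Eventually $t_1\ge1$, and then \eqref{flux} and the Lipschitz bounds give
\[
\delta\le C\int_0^{t_1}x'b'\le C\int_0^{t_1}x'\int_0^{t_1}b'\le Cq_\mu(\delta)q_\nu(\delta),
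\]
with $C$ independent of $\delta$. This contradicts (H).

Thus $T$ is bounded, and $x'$ and $b'$ are comparable to $1/T$. So are the masses of $P$ and $Q$. Since $\bar\mu=x'P$ has mass one, $T$ is also bounded below. Compactness follows from the Lipschitz bounds.
\end{proof}

\section{One step of the branching rule}\label{sec:step}

Let $I$ be a compact interval, $\Gamma$ a Jordan curve around $I$, and $D$ a bounded domain containing $\Gamma$ and its interior, both symmetric with respect to $\R$. An admissible function on $\Gamma$ factors uniquely as $p=e^q/\overline Y$. Here $e^q$ is holomorphic without zeros inside $\Gamma$, and $\overline Y$ is holomorphic without zeros outside, with $\overline Y(z)\sim z$ at infinity. We define $\overline\Delta_p\in M(D)$ by
\[
\la f,\overline\Delta_p\ra=\oint_\Gamma f\,\overline Y'/\overline Y\,dz=-\oint_\Gamma f\,p'/p\,dz .
\]
For $x\in I^n$ and $\psi\in H^\infty(D)$ real on $\R$, let $\E_\psi$ denote the law of $x'$ tilted by $e^{-\al n\la\psi,\Delta\ra}$.

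\begin{lemma}\label{step}
Let $\Phi$ be holomorphic on $M(D)$ and bounded on bounded sets. There are coefficients $A_j(p,\Phi)$, linear and continuous in $\Phi$ and holomorphic in the admissible function $p$, with $A_0=\Phi(\overline\Delta_p)$, such that, whenever $p=G_{\mu_x}+\psi'$ is admissible,
\[
\E_\psi[\Phi(\Delta)]=\sum_{j<K}n^{-j}A_j(p,\Phi)+O(n^{-K}).
\]
The error is locally uniform in $p$, for the uniform norm on a neighborhood of $\Gamma$.
\end{lemma}

\begin{proof}
Let
\[
Y(z)=\frac{\prod_i(z-x_i)}{\prod_j(z-x'_j)}=\Big(\sum_i\frac{\omega_i}{z-x_i}\Big)^{-1},
\]
so that $\la f,\Delta\ra=\oint fY'/Y$. Both $Y$ and $1/Y$ are bounded on compact subsets of $\C\setminus I$, uniformly in $n$.

For $z$ outside $\Gamma$, consider the vector field $Z_z=\sum_j(\Res_{x'_j}Y)(z-x'_j)^{-1}\partial_{x'_j}$. The product of its $j$th component with \eqref{DA} vanishes at both ends of the range of $x'_j$. In this product the factors $x'_j-x'_k$ cancel. Integrating by parts and summing the residues, we find, for smooth $H$,
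\begin{equation}\label{loop}
\al n\,\E_\psi\big[H\,[pY]_-(z)\big]=\E_\psi\big[(Y'(z)-1)H-Z_zH\big].
\end{equation}
The same residue computation gives
\begin{equation}\label{ZY}
Z_zY(t)=Y(t)\Big(1-\frac{Y(z)-Y(t)}{z-t}\Big).
\end{equation}

Let $V=Y-\overline Y$. We have $[p\overline Y]_-=0$, and $V/\overline Y$ is holomorphic outside $\Gamma$ and vanishes at infinity. Therefore
\[
V=\overline Y\,\big[e^{-q}[pY]_-\big]_- .
\]
Apply this to \eqref{loop} with $H=V(z_1)\cdots V(z_k)$. In view of \eqref{ZY}, the moments of $V$ of order $k+1$ are equal to $1/n$ times a linear expression in the moments of orders $k-1$, $k$ and $k+1$. This expression consists of derivatives and contour integrals, and it is holomorphic in $p$.

Since $V$ is bounded, we can iterate this identity any finite number of times, moving the contours slightly towards $I$ at each step. Thus each moment has an expansion in $1/n$, and those of order $k$ are $O(n^{-k/2})$. Because $\overline{V(z)}=V(\bar z)$, Cauchy's formula gives $\E_\psi\|V\|^{2K}=O(n^{-K})$ for the uniform norm near $\Gamma$.

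Finally, $\Phi(\Delta)$ is a bounded function of $Y$, holomorphic near $\overline Y$. It differs from its Taylor polynomial of degree $2K-1$ at $\overline Y$ by $O(\|V\|^{2K})$, and the claim follows.
\end{proof}

As a first application, we obtain the analogue of \eqref{mono} for the limit problem.

\begin{lemma}\label{gbound}
For every solution of \eqref{uv} and $z\in I_1$, we have $\theta\min\supp\nu\le g(z)\le\theta\max\supp\nu$. The inequalities are strict unless $\theta=0$ or $\nu$ is a Dirac mass.
\end{lemma}

\begin{proof}
Approximate $\nu$ by empirical measures carried by the convex hull $I$ of its support, and apply the previous proof with $\psi'=\tilde g-\theta z$. Then $Y$ converges in probability to the factor $\overline Y$ of $\tilde p_z$. Hence $1/\overline Y$ is the Cauchy transform of a probability measure on $I$. By the mirror image of \eqref{order0}, $g(z)$ is $\theta$ times the mean of this measure. If the mean is an endpoint $e$ of $I$, then $\overline Y(b)=b-e$. In that case $(b-e)G_\nu(b)$ is holomorphic inside $\Gamma_2$, so $\nu=\delta_e$.
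\end{proof}

\section{The coefficients of the expansion}\label{sec:coef}

\subsection{The residual of a truncated series}
Let $F_0,\dots,F_K$ be analytic functions of $(\theta,\mu,\nu)$. We extend them to pairs of equal mass $s$ by
\[
F_k(\theta;s\mu,s\nu)=s^{2-k}F_k(\theta/s;\mu,\nu).
\]
For $h=1/n$ and $\mu=\mu_x$, the error made by $\sum_kn^{2-k}F_k$ in \eqref{branch}, when the point $c$ is removed, is
\[
\mathcal R=\frac1\al\log\E\exp\al\Big[\frac{\theta c}h\la\id,\Delta\ra+\sum_{k=0}^Kh^{k-2}\big(F_k(\theta;\mu-h\Delta,\nu-h\delta_c)-F_k(\theta;\mu,\nu)\big)\Big].
\]

Write the differential of $F_k$ as a pair of functions $(\varphi_k,\tilde\varphi_k)$, and let $g_k=\varphi_k'$, $\tilde g_k=\tilde\varphi_k'$ and $\psi=\varphi_0-\theta c\,\id$. Since $\Delta$ is bounded in $M(D)$, Taylor's formula shows that the bracket equals
\[
-n\la\psi,\Delta\ra-n\tilde\varphi_0(c)+\sum_{k=1}^Kh^{k-1}\mathcal W_k(\Delta)+O(h^K).
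\]
Here $\mathcal W_k$ is a polynomial in $\Delta$. It is the sum of $-\la\varphi_k,\Delta\ra-\tilde\varphi_k(c)$ and of terms which involve only $F_0,\dots,F_{k-1}$.

Assume that $G_\mu+t\psi'$ is admissible for all $t\in[0,1]$. We apply Lemma \ref{step} to the exponential of the sum of the $\mathcal W_k$, and also to
\[
\log\E e^{-\al n\la\psi,\Delta\ra}=-\al n\int_0^1\E_{t\psi}\la\psi,\Delta\ra\,dt .
\]
We obtain, locally uniformly,
\begin{equation}\label{res}
\mathcal R=\sum_{k=0}^Kh^{k-1}R_k(\theta,\mu,\nu,c)+O(h^K),
\end{equation}
where $R_k$ is analytic and depends only on $F_0,\dots,F_k$.

Let $p_c=G_\mu+g_0-\theta c$. The derivative in $c$ of $\log\E e^{-\al n\la\psi,\Delta\ra}$ is $\al n\theta\,\E_\psi\la\id,\Delta\ra$, and $\partial_c\la\varphi_k,\overline\Delta_{p_c}\ra=-\theta\oint g_k/p_c$. Hence
\begin{equation}\label{dR}
\partial_cR_0=-\theta\oint z\,\frac{p_c'}{p_c}\,dz-\tilde g_0(c),\qquad\partial_cR_k=\theta\oint\frac{g_k}{p_c}\,dz-\tilde g_k(c)+S_k(c)\quad(k\ge1).
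\end{equation}
The function $S_k$ is built from the derivatives of $F_0,\dots,F_{k-1}$ and from the coefficients $A_j(p_c,\cdot)$. It no longer involves the parameter $t$. It is therefore holomorphic also for complex $c$, as long as $p_c$ is admissible and $c$ lies in the domain on which the $F_j$ are analytic. We denote by $\tilde S_k$ the function obtained by exchanging the two measures.

\subsection{The series at zero coupling}

\begin{lemma}\label{formal}
The coefficients in \eqref{taylor} have expansions $L_d=\sum_{k\ge0}n^{2-k}L_{d,k}$ for large $n$. The formal power series $\hat F_k=\sum_d\theta^dL_{d,k}$ satisfy $R_k=0$ for all $k$.
\end{lemma}

\begin{proof}
Assume the first claim in degrees less than $d$. Let $\mathcal R$ be the residual of $\sum_{e<d}\theta^eL_e$, with $\nu=\mu_b$ and $c=b_n$, for $x$ and $b$ in a bounded set. For small real $\theta$ the admissibility condition holds, because it holds for $G_\mu$. Thus \eqref{res} is valid for every $K$. The $\theta$-derivatives of $\mathcal R$ grow at most polynomially in $n$. By interpolation, \eqref{res} may be differentiated in $\theta$ any number of times.

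By \eqref{branch}, $\mathcal R=O(\theta^d)$, and its coefficient of $\theta^d$ is $L_d(\mu_x,\mu_b;n)$ minus a quantity which does not depend on $b_n$. By \eqref{res}, this coefficient is $O(n)$. So replacing one coordinate of $b$ by $0$ changes $L_d$ by $O(n)$. Since $L_d=0$ when $b=0$, we get $L_d=O(n^2)$. As $L_d$ is rational in $n$ and empirical measures are dense, the first claim holds in degree $d$.

Comparing $\mathcal R=O(\theta^d)$ with \eqref{res}, and using density again, we see that the Taylor coefficients of $R_k$ of degree less than $d$ vanish. They depend only on the $L_e$ with $e<d$, and $d$ is arbitrary.
\end{proof}

\subsection{The analytic continuation}

\begin{proposition}\label{coef}
There are functions $F_k$, analytic at every regular triple, whose Taylor series at $\theta=0$ are the $\hat F_k$. They satisfy $D_\mu F_0=g$, and $R_k=0$ for all $k\ge0$ and $c\in I_2$.
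\end{proposition}

\begin{proof}
Fix a regular triple $(\theta_*,\mu,\nu)$. We construct $F_k$ near the segment $[0,\theta_*]\times\{(\mu,\nu)\}$ by induction on $k$, beginning with its derivatives. Let $(g_0,\tilde g_0)=(g,\tilde g)$ and, for $k\ge1$,
\begin{equation}\label{rec}
(g_k,\tilde g_k)=(\operatorname{Id}-\K)^{-1}(\tilde S_k,S_k).
\end{equation}
By Lemma \ref{adm}(i) and the induction hypothesis, $S_k\in H^\infty(D_2(R))$ and $\tilde S_k\in H^\infty(D_1(R))$. They are holomorphic in the data when the measures vary in $M(D_i(r_0))$ with $r_0<r$. By Lemma \ref{fred}, $(g_k,\tilde g_k)$ is analytic at each point of the segment.

These local definitions agree. Indeed, a solution of \eqref{rec} restricts to a solution on slightly smaller domains, and the domains depend continuously on $\theta$.

By \eqref{order0} and \eqref{rec}, the pair $(g_k,\tilde g_k)$ makes the right side of \eqref{dR} vanish, as well as its mirror image. By Lemma \ref{formal} and the symmetry of the $L_d$, so does the pair $(D_\mu\hat F_k,D_\nu\hat F_k)$. The contour integrals in \eqref{dR} carry a factor $\theta$, so these two equations have only one solution in formal power series. Hence the Taylor series of $(g_k,\tilde g_k)$ at $\theta=0$ is $(D_\mu\hat F_k,D_\nu\hat F_k)$.

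By homogeneity, $\theta\partial_\theta\hat F_k=\int zD_\mu\hat F_k\,d\mu$. For measures on the intervals that are close to $(\mu,\nu)$, we therefore define
\begin{equation}\label{Fk}
F_k(\theta;\mu,\nu)=\int_0^\theta\int z\,g_k(\theta';\mu,\nu)(z)\,d\mu(z)\,\frac{d\theta'}{\theta'} .
\end{equation}
Its Taylor series is $\hat F_k$. By the identity theorem in $\theta$, $D_\mu F_k=g_k$ and $D_\nu F_k=\tilde g_k$ along the whole segment. Thus the differential of $F_k$ extends holomorphically to neighborhoods in the spaces $M(D_i(r_0))$. It remains a closed form by density, and so $F_k$ extends as well. This completes the induction.

Finally, for $c\in I_2$, Lemma \ref{adm}(ii) shows that $R_k$ is defined and analytic in $\theta$ along the segment. Its Taylor series at $0$ vanishes by Lemma \ref{formal}.
\end{proof}

The $F_k$ inherit the following properties from their Taylor series. Dilating either measure is the same as multiplying $\theta$. Translating $\mu$ by $t$ adds $\theta t\int b\,d\nu$ to $F_0$ and does not change the other $F_k$, and similarly for $\nu$. For $k\ge1$, $F_k$ vanishes when $\theta=0$ or $\nu$ is a Dirac mass. For $\beta=2$, the $F_k$ with $k$ odd vanish.

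\section{The expansion and the transition probabilities}\label{sec:main}

\subsection{The expansion of the spherical integral}

\begin{theorem}\label{main}
Let $\beta>0$ and $\theta>0$, and assume that $\mu$ and $\nu$ satisfy {\rm(H)}. Let $x^N,b^N\in\R^N$ be such that $\mu_{x^N}\to\mu$ and $\mu_{b^N}\to\nu$ weakly, and
\[
\max_i\operatorname{dist}(x^N_i,I_1)\to0,\qquad\max_j\operatorname{dist}(b^N_j,I_2)\to0 .
\]
Then, for every $K$,
\[
\I_N(\theta;x^N,b^N)=\sum_{k=0}^KN^{2-k}F_k(\theta;\mu_{x^N},\mu_{b^N})+O(N^{1-K}),
\]
where the $F_k$ are the analytic functions of Proposition \ref{coef}. For $\beta=2$ only even $k$ occur.
\end{theorem}

The idea is to apply \eqref{branch} until the remaining system is so small and so weakly coupled that its Taylor series can be used. We have to stay among regular triples along the way. This is why the order of removal is chosen as a function of the current state.

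\begin{proof}
By scaling we take $\theta=1$. We order $b=b^N$ increasingly. By continuity we may assume that $x^N$ has distinct coordinates. Fix $K\geq2$.

A \emph{state} is a pair $(x,S)$, where $S$ is an interval of $n$ indices and $x\in\R^n$ is obtained from $x^N$ by successive interlacings. To it we attach the triple $(N/n,\mu_x,\mu_{b_S})$ and the numbers
\[
J(x,S)=J_n(x,Nb_S),\qquad\Psi(x,S)=\exp\Big(\al\sum_{k=0}^Kn^{2-k}F_k(N/n;\mu_x,\mu_{b_S})\Big).
\]
A step removes the first or the last index $j$ of $S$ and leads to a state $(x',S')$.

\smallskip\noindent
\emph{Step 1. Three families of states.} Given $\varepsilon,\varepsilon'>0$, we consider the states such that
\[
\text{(a) } n\ge(1-3\varepsilon)N,\qquad\text{(b) } S\subset[\varepsilon N,(1-\varepsilon)N]\text{ and }n\ge\varepsilon'N,\qquad\text{(c) } \frac Nn\osc x\,\osc b_S\le\varepsilon_0 .
\]
We claim that, for a suitable $\varepsilon$ and any $\varepsilon'$, every sequence of such states with $N\to\infty$ has a subsequence whose triples converge to a regular triple, with supports converging into its intervals. In case (c) we first translate and rescale.

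In case (a), interlacing keeps the triple close to $(1,\mu,\nu)$, which is regular by Proposition \ref{exist}. We fix $\varepsilon$ so small that Proposition \ref{ift} applies. In case (b), the quantile function of $\nu$ is continuous, so $\mu_{b_S}$ converges, without outliers, to the normalized part of $\nu$ between two quantiles. By (H), this part is either a Dirac mass or dominates a multiple of the Lebesgue measure on the interval which supports it. In both cases Proposition \ref{exist} applies, whatever the limit of $\mu_x$. In case (c) we use the first claim of that proposition.

It follows from \eqref{res} and Proposition \ref{coef} that, uniformly in the three families,
\begin{equation}\label{one}
\E\big[e^{\al Nb_j\la\id,\Delta\ra}\Psi(x',S')\big]=\Psi(x,S)\big(1+O(n^{-K})\big).
\end{equation}
By \eqref{branch}, the same identity holds exactly for $J$. We let $\mathbb P$ and $\mathbb Q$ be the chains whose steps have the law \eqref{DA} tilted respectively by
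\[
e^{\al Nb_j\la\id,\Delta\ra}J(x',S')\qquad\text{and}\qquad e^{\al Nb_j\la\id,\Delta\ra}\Psi(x',S').
\]

\smallskip\noindent
\emph{Step 2. Monotonicity.} Suppose that $x$ lies in an interval of length $\ell$ and that $j$ is the last index of $S$. We consider family (b) with $\ell$ bounded, and family (c) with $\osc x$ replaced by $\ell$. By \eqref{mono}, the tilt of $\mathbb P$ is nonincreasing in $x'$. For $\mathbb Q$, the derivative in $x'_i$ of the logarithm of the tilt is
\[
\al\Big[(n-1)\Big(g_0(x'_i)-\frac N{n-1}b_j\Big)+g_1(x'_i)+O\Big(\frac1{n\ell}\Big)\Big].
\]
We claim that it is at most $o(1)/\ell$ as $n\to\infty$. By Step 1 we may assume that the (rescaled) triples converge. The first term is nonpositive by Lemma \ref{gbound}. If the limit has positive coupling and its second measure is not a Dirac mass, this term is of order $-n/\ell$ and dominates. Otherwise $g_1$ vanishes at the limit, and the claim holds again.

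Since $\sum x'_i$ varies in an interval of length $\ell$, both tilts have the form required in Lemma \ref{contract} when $n$ is large. The mirror statement holds when $j$ is the first index.

\smallskip\noindent
\emph{Step 3. The strategy.} We first remove $\lceil\varepsilon N\rceil+1$ indices from each end, which keeps us in family (a). We then proceed in rounds. At the start of a round, $x$ is known to lie in an interval $[a,a+\ell]$, with $\ell=|I_1|+1$ for the first round. We set
\[
\chi=\frac Nn\,\ell\,\osc b_S .
\]

Let $m=7\Lambda$, and cut out of $S$ consecutive blocks, $m$ in number, of size $n'=\lfloor n/m\rfloor$. Call a block good if the oscillation of $b$ on it is at most $\frac65\frac{n'}n\osc b_S$. For large $n$, at least $\Lambda$ blocks are good. We remove indices from the two ends until $S$ runs from the first good block to the last one. Its size is then at least $\Lambda n'$.

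If the mean of the current $x$ is at most $a+\ell/2$, we remove indices from the top until only the first good block is left. The round succeeds if $x$ then lies in $[a,a+3\ell/4]$. Otherwise we remove indices from the bottom until only the last good block is left, and the round succeeds if $x$ lies in $[a+\ell/4,a+\ell]$.

A successful round replaces $n$ by $n'$ and $\ell$ by $3\ell/4$, so it multiplies $\chi$ by at most $9/10$. During a round, $\frac Nn\ell\osc b_S$ stays below $2m\chi$. Therefore the first few rounds, whose number is bounded, take place in family (b) for a suitable $\varepsilon'$, and all later ones take place in family (c).

We stop after the first round which fails, or after the first round which ends with $n\le N^\delta$. Let $\mathcal S$ be the event that no round fails. By Step 2 and Lemma \ref{contract},
\begin{equation}\label{succ}
\mathbb P(\mathcal S)\ge1-e^{-cN^\delta}\qquad\text{and}\qquad\mathbb Q(\mathcal S)\ge1-e^{-cN^\delta}
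\end{equation}
for large $N$. On $\mathcal S$, the final state satisfies $N^\delta/2m\le n\le N^\delta$ and $\chi\le CN^{-\gamma(1-\delta)}$, where $\gamma=\log(10/9)/\log2m$. We fix $\delta>0$, depending only on $\al$, so small that $n^2\chi\le N^{-\delta}$.

\smallskip\noindent
\emph{Step 4. The final state.} After translating and rescaling, both spectra lie in $[0,1]$ and the coupling is $\chi$. Then $J_n(x,n\theta b)$ is the mean of $e^{\theta\zeta}$ for a random variable $\zeta\in[0,\al n^2]$. So $\I_n$ is holomorphic and bounded in $|\theta|\le1/(2\al n^2)$, and its Taylor remainder of degree $d$ at $\theta=\chi$ is $O((n^2\chi)^{d+1})$. The corresponding remainder for $\log\Psi$ is $O(n^2\chi^{d+1})$. By Lemma \ref{formal}, the two Taylor polynomials differ by $O(n^{1-K})$. Taking $d=K$, we find that, on $\mathcal S$, the final state satisfies
\begin{equation}\label{final}
J/\Psi=1+O(N^{-\delta(K-1)}).
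\end{equation}

\smallskip\noindent
\emph{Step 5. Conclusion.} By \eqref{one}, the likelihood ratio of the two stopped chains is
\[
\frac{d\mathbb P}{d\mathbb Q}=\frac{(J/\Psi)(\text{final state})}{(J/\Psi)(\text{initial state})}\prod_{n\ge N^\delta/2m}\big(1+O(n^{-K})\big).
\]
Integrating over $\mathcal S$ and using \eqref{succ} and \eqref{final}, we obtain $J/\Psi=1+O(N^{-\delta(K-1)})$ at the initial state. Since $\delta$ does not depend on $K$ and the $F_k$ are locally bounded, the theorem follows by applying this with a larger value of $K$.
\end{proof}

\subsection{The transition probabilities and the value function}
Inserting Theorem \ref{main} in \eqref{heat} gives the asymptotics of the Dyson Brownian motion in any fixed time.

\begin{corollary}
Under the assumptions of Theorem \ref{main}, for every $\tau>0$ and $K\ge2$, the formula \eqref{heat} for $p_N(\tau;x^N,b^N)$ remains valid, up to a factor $1+O(N^{1-K})$, when $J_N$ is replaced by
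\[
\exp\Big(\al\sum_{k=0}^KN^{2-k}F_k(1/\tau;\mu_{x^N},\mu_{b^N})\Big).
\]
\end{corollary}

We end with the control problem. Let $E(\nu)=-\frac12\iint\log|b-b'|\,d\nu\,d\nu$. By \cite{GZ,G}, the minimal cost of steering the Dyson equation from $\mu$ to $\nu$ in time $\tau$ is
\[
U(\mu,\tau)=\frac{M_2(\mu)+M_2(\nu)}{2\tau}-F_0(1/\tau;\mu,\nu)+\frac12\log\tau+2E(\nu)-\frac34 .
\]
This is the value function of the target problem of \cite{BLS} without running cost.

\begin{corollary}
Assume that $\nu$ is supported by a compact interval on which it has a density bounded below, and that $E(\nu)<\infty$. Then $U$ is analytic at every compactly supported $\mu$ and every $\tau>0$. The optimal feedback is $-D_\mu U(x)=g(x)-x/\tau$, with $g$ given by \eqref{g} for $\theta=1/\tau$, and $U$ is a classical solution of
\[
\partial_\tau U+\frac12\int|D_\mu U|^2d\mu-\frac12\iint\frac{D_\mu U(x)-D_\mu U(y)}{x-y}\,d\mu(x)\,d\mu(y)=0 .
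\]
\end{corollary}

The last term is the weak form of $\int D_\mu U\,H[\mu]\,d\mu$, where $H$ is the Hilbert transform, so this is the HJB equation of \cite{BLS} in the variable $\tau=T-t$.

\begin{proof}
Analyticity and the formula for $D_\mu U$ follow from Propositions \ref{exist} and \ref{coef}. We compute $\theta^3\oint\hat B^3dX=-3\theta^3\oint X\hat B^2d\hat B$ in the annulus, using the first identity of \eqref{mat} on the left and the second on the right. This gives
\[
\int g^2d\mu+\iint\frac{g(x)-g(y)}{x-y}\,d\mu(x)\,d\mu(y)=\theta^2M_2(\nu).
\]
Together with $\theta\partial_\theta F_0=\int xg\,d\mu$, which is \eqref{Fk}, this is the stated equation.
\end{proof}

\end{document}
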